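# Travelling-wave resolution and a multidimensional Tartar theorem for scalar conservation laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** Panov proved a compactness criterion for scalar conservation laws with continuous flux, and deduced that periodic entropy solutions decay to their mean if the flux is non-degenerate at that mean. We remove the non-degeneracy assumptions. In any dimension, every periodic entropy solution converges to a countable superposition of travelling waves whose velocities depend only on the equation, and we describe all limit profiles. The same holds for almost periodic and stationary random solutions, and with anisotropic degenerate diffusion. We also extend Tartar's theorem on the support of Young measures to all dimensions, and obtain Panov's compactness criterion as the limiting case of an explicit inequality.

## 1. Introduction

Throughout, an *interval* $J$ is a set $[a,b]$ with $a<b$, and $s\vee k=\max(s,k)$.

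### 1.1. Previous results

Consider $u_t+\operatorname{div}\varphi(u)=0$ with $\varphi\in C(\mathbb R;\mathbb R^n)$. After work of Chen–Frid [2], Debussche–Vovelle [5] and Dafermos [4], Panov [9, Theorem 1.3] proved the following. All $L$-periodic entropy solutions with mean $I$ converge to $I$ if and only if no function $\xi\cdot\varphi$, with $\xi\ne0$ in the dual lattice $L'$, is affine near $I$.

He later extended this criterion to Besicovitch almost periodic data [12] and to periodic solutions of degenerate parabolic equations [14]. See [3, 6] for parabolic results under stronger hypotheses. For $n=1$ he also treated the case where the criterion fails: the solution then converges to a single travelling wave [10, 12, 13]. To my knowledge, the limit has not been identified for general flux when $n\ge2$.

The decay theorem rests on a compactness theorem [9, Theorem 1.1]. Let $u_k\rightharpoonup u$ weakly-$*$ in $L^\infty(O)$, where $O\subset\mathbb R^d$ is open, and let $\Phi(x,s)$ be a Carathéodory flux with $L^2_{loc}$ bounds. Suppose that $\operatorname{div}[\Phi(x,u_k\vee p)-\Phi(x,p)]$ is precompact in $W^{-1,q}_{loc}$, $q>1$, for every $p$. If for a.e. $x$ no function $\xi\cdot\Phi(x,\cdot)$ with $\xi\neq0$ is constant near $u(x)$, then $u_k\to u$ strongly.

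More precisely, near each interior point of the convex hull of the support of the Young measure, Panov finds a degenerate direction $\xi$. That direction depends on the point. For conservation laws in one space variable, Tartar's theorem [15] gives one direction for the whole convex hull.

### 1.2. The long-time limit

We treat the equation
$$u_t+\operatorname{div}\varphi(u)-D^2:A(u)=0,\qquad t>0,\ x\in\mathbb R^n .$$
Here $\varphi$ and the symmetric matrix $A$ are continuous, and $A(s)-A(r)\ge0$ for $s\ge r$. Conservation laws are the case $A=0$.

Put $Z=\mathbb R\times\mathbb R^n\times\mathrm{Sym}_n$ and $\Phi(s)=(s,\varphi(s),A(s))\in Z$. For a $Z$-valued function $F=(F^0,F',F'')$, where primes label components, write
$$\mathcal DF=\partial_tF^0+\operatorname{div}F'-D^2:F''.$$
We use only Kruzhkov's inequalities, in the equivalent form
$$\mathcal D\,\Phi(u)=0,\qquad \mathcal D\,\Phi(u\vee k)\le0\quad(k\in\mathbb R).\tag{1}$$
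The entropy solutions in the papers above all satisfy (1).

Let $(\Omega,\mathbb P)$ be a standard probability space with a jointly measurable, measure-preserving action $(\tau_x)_{x\in\mathbb R^n}$. Put $U_xf=f\circ\tau_x$. A *homogeneous solution* is a function $u\in L^\infty((0,\infty)\times\Omega)$ such that $(t,x)\mapsto u(t,\tau_x\omega)$ satisfies (1) for a.e. $\omega$.

The periodic case is $\Omega=\mathbb R^n/L$ with $U_yf(x)=f(x+y)$. The definition also covers stationary random solutions and almost periodic solutions (§6).

Limits $t\to\infty$ are taken along the Lebesgue points of $t\mapsto u(t)\in L^1(\Omega)$. They are ordinary limits when this map is continuous. The mean $I=\mathbb Eu(t)$ is constant by (1).

For an interval $J$, define a subspace $W_J\subset\mathbb R^n$ by
$$W_J^\perp=\{\xi:\ \xi\cdot\varphi\text{ is affine on }J\text{ and }\xi\cdot A\xi\text{ is constant on }J\}.$$
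Let $c_J\in W_J^\perp$ be the vector such that $\xi\cdot c_J$ is the slope of $\xi\cdot\varphi$ on $J$ for all $\xi\in W_J^\perp$. We show in §4 that
$$c(\lambda):=c_{[\lambda,\lambda+\delta]}\qquad(\delta>0\text{ small})$$
is a well-defined Borel function with at most countably many values $c_1,c_2,\dots$. Set
$$\beta_j(s)=\int_0^s\mathbf 1_{\{c(\lambda)=c_j\}}\,d\lambda,\qquad G_tv=\sum_jU_{-tc_j}\beta_j(v).$$
For bounded $v$ the series converges uniformly, and $G_0v=v$. On the torus,
$$G_tv(x)=\sum_j\beta_j\big(v(x-c_jt)\big).$$

Finally, let $\mathcal P$ be the set of $v\in L^\infty(\Omega)$ such that
$$\mathbb P(v\ge b,\ U_yv\le a)=0\qquad\text{for all }a<b\text{ and all }y\in W_{[a,b]}.\tag{2}$$

**Theorem 1.**

(i) For every homogeneous solution $u$ there is a unique $v\in\mathcal P$ such that
$$\lim_{t\to\infty}\|u(t)-G_tv\|_{L^1(\Omega)}=0 .$$

(ii) For every $v\in\mathcal P$, the function $G_tv$ is a homogeneous solution for all $t\in\mathbb R$, with equality in (1). Moreover, $\|(G_tv-G_t\tilde v)^+\|_1=\|(v-\tilde v)^+\|_1$ for $v,\tilde v\in\mathcal P$.

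In particular, the limit profile inherits the comparison principle and $L^1$-contraction whenever the solutions have them. Infinitely many waves can be necessary, even for $n=2$ with smooth flux and data (§6).

**Corollary 2.** Let $v$ be as in Theorem 1(i), with essential infimum $v_-$ and essential supremum $v_+$.

(a) If $v_-<v_+$, then $W_{[v_-,v_+]}$ does not act ergodically. All homogeneous solutions with mean $I$ converge to $I$ if and only if $W_J$ acts ergodically for every $J$ containing $I$ in its interior.

(b) In the periodic or almost periodic case with frequency group $\Gamma$ (so $\Gamma=L'$ on the torus),
$$\sup_{\mathbb Eu=I}\ \lim_{t\to\infty}\|u(t)-I\|_2^2=\sup\big\{(b-I)(I-a):\ I\in[a,b],\ \Gamma\cap W_{[a,b]}^\perp\ne\{0\}\big\},$$
where $\sup\emptyset=0$.

(c) Suppose that every line in $\mathbb R^n$ acts ergodically, as happens for mixing actions and for ergodic actions with $n=1$. Then $G_tv=U_{-tc}v$ is a single wave, and $\varphi(s)-cs$ and $A(s)$ are constant on $[v_-,v_+]$.

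The decay criteria of [9, 12, 14] are the case of (b) in which the right side vanishes. The one-dimensional convergence theorems of [10, 12, 13] are contained in (c).

### 1.3. Compactness

Let $u_k$ be bounded in $L^\infty(O)$, $O\subset\mathbb R^d$, and generate the Young measure $(\nu_x)$.

**Theorem 3.** Let $\Phi\in C(\mathbb R;\mathbb R^d)$. Suppose that for every $p$ the sequence $\operatorname{div}\Phi(u_k\vee p)$ is locally bounded in the space of measures. Then for a.e. $x$ there is $\xi\ne0$ such that $\xi\cdot\Phi$ is constant on the whole convex hull of $\operatorname{supp}\nu_x$.

The hypothesis holds for bounded sequences of entropy solutions of $\operatorname{div}\Phi(u)=0$, since the measures are then nonpositive and are divergences of uniformly bounded fields.

The conclusion is optimal. If $\xi\cdot\Phi$ is constant on $J$, then the functions $h(k\xi\cdot x)$, with $h$ periodic and $J$-valued, are entropy solutions. They generate any prescribed probability measure on $J$.

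Under Panov's precompactness hypothesis alone, the conclusion of Theorem 3 is false (§3.3), but an inequality survives. Let $W^{-1,1}$ be the space of distributions $f_0+\operatorname{div}f$ with $f_0,f\in L^1$, with the quotient norm.

**Theorem 4.** Let $\Phi(x,s)$ be a Carathéodory map with $\max_{|s|\le M}|\Phi(\cdot,s)|\in L^1_{loc}(O)$ for all $M$. Suppose that $\operatorname{div}[\Phi(x,u_k\vee p)-\Phi(x,p)]$ is precompact in $W^{-1,1}_{loc}$ for every $p$. Then for a.e. $x$, and all $a<p<b$ such that $\Phi(x,[a,b])$ lies in no affine hyperplane,
$$\nu_x((-\infty,a])\;\nu_x([b,\infty))\le d\Big(\sqrt{\nu_x((a,p))}+\sqrt{\nu_x((p,b))}\Big).\tag{3}$$

Under Panov's non-degeneracy condition, take $p=u(x)$ and let $a,b\to p$. Then $\nu_x$ is carried by one side of its barycentre, so it is a Dirac mass. Thus (3) contains [9, Theorem 1.1], under weaker integrability assumptions.

**Ideas used.** The use of one-sided neighbourhoods of a level, and the comparison of flux increments with their maximal oscillation, come from Panov's localization principle [9]. We replace his H-measures by Auerbach's extremal choice of basis. This reduces the problem to a perturbation of the two-state rigidity of divergence-free matrix fields (cf. [7]). The level-set viewpoint is that of the kinetic formulation [8]. The frequency splitting in §3.2 is that of the Murat–Tartar div–curl lemma.

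## 2. Two lemmas on continuous curves

Let $\Phi$ be a continuous curve in a finite-dimensional space. For $J=[a,b]$ put
$$V_J=\operatorname{span}\{\Phi(s)-\Phi(r):r,s\in J\},\qquad \theta_J(s)=\frac{\min(s\vee a,b)-a}{b-a}.$$
The space $V_J$ increases with $J$, and $V_{[a,b]}=V_{[a,p]}+V_{[p,b]}$. Matrices carry the Hilbert–Schmidt norm.

**Lemma 5.** Let $m=\dim V_J\ge1$. There are $p_1,\dots,p_m\in(a,b]$ such that the vectors $e_i=\Phi(p_i)-\Phi(a)$ form a basis of $V_J$, and
$$F_i(s):=\Phi(s\vee a)-\Phi(s\vee p_i)+e_i=\theta_J(s)e_i+\sum_jR_{ij}(s)e_j,\tag{4}$$
where the matrix $R$ is continuous and $|R|\le2m\,\mathbf 1_{(a,b)}$.

*Proof.* Choose $p_i\in J$ maximizing $|\det(e_1,\dots,e_m)|$ in $V_J$. The maximum is positive. By Cramer's rule, the coordinates of $\Phi(s)-\Phi(a)$ in this basis lie in $[-1,1]$ for all $s\in J$.

We have $F_i(s)=\Phi(\min(s\vee a,p_i))-\Phi(a)$, so $|R|\le m+\sqrt m$. Also $F_i(s)=0$ for $s\le a$ and $F_i(s)=e_i$ for $s\ge b$. Hence $R$ vanishes outside $(a,b)$. ∎

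The essential point is that the bound on $R$ depends only on the dimension.

Call $J$ *elementary* if, for every finite Borel measure $\nu$ and every $\varepsilon>0$, there is an interval $J'\subset J$ with $V_{J'}=V_J$ and $\nu(J')<\varepsilon$.

**Lemma 6.**

(i) $V_{[a+\varepsilon,b-\varepsilon]}=V_{[a,b]}$ for small $\varepsilon>0$.

(ii) Every interval has a partition $a=a_0<\dots<a_r=b$ into elementary intervals $J_l=[a_{l-1},a_l]$.

(iii) Let $f$ be a real function with $f(x)\ge b$ and $f(x+h_1+\dots+h_r)\le a$. Put $x_l=x+h_{l+1}+\dots+h_r$. Then $f(x_l)\ge a_l$ and $f(x_l+h_l)\le a_{l-1}$ for some $l\in\{1,\dots,r\}$.

*Proof.* (i) These subspaces increase as $\varepsilon\downarrow0$, so they stabilize. By continuity the final one is $V_{[a,b]}$.

(ii) For each $p$, the space $V_{[p,p+\delta]}$ is independent of $\delta$ for small $\delta$. Such an interval is elementary: choose $\delta'\le\delta$ with $\nu((p,p+\delta'])<\varepsilon$, and shrink $[p,p+\delta']$ using (i). The same applies to $[p-\delta,p]$.

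Let $p$ be the supremum of the $s\le b$ for which $[a,s]$ has the required partition. The left-sided intervals show that $[a,p]$ has one. The right-sided intervals then show that $p=b$.

(iii) Take the least $l\ge1$ with $f(x_l)\ge a_l$. ∎

## 3. Compactness

### 3.1. Proof of Theorem 3

We prove that for every interval $J=[a,b]$ and every compact $K\subset O$,
$$\lim_{\rho\to0}\ \limsup_{k\to\infty}\ \sup_{h\in V_J,\ |h|\le\rho}\big|\{x\in K:\ u_k(x)\ge b,\ u_k(x+h)\le a\}\big|=0.\tag{5}$$
This is trivial if $V_J=\{0\}$. Otherwise take $\zeta\in C_c^\infty(O;[0,1])$ equal to $1$ on $K$, and put $\bar\nu=\int\zeta^2\nu_x\,dx$.

With the notation of Lemma 5, let $\partial_i=e_i\cdot\nabla$, $g=\zeta\theta_J(u_k)$ and $S=\zeta R(u_k)$. By (4),
$$\partial_ig+\sum_j\partial_jS_{ij}=\mu_i:=\operatorname{div}\big(\zeta F_i(u_k)\big).$$
The total masses of the $\mu_i$ are bounded uniformly in $k$.

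Let $B$ be the kernel of $(1-\Delta)^{-1}$ on $\mathbb R^m$. It is a probability density with $\nabla B\in L^1$. Define
$$K_rg(x)=\int B(y)\,g\Big(x-r\sum_i y_ie_i\Big)dy,\qquad\text{so that}\qquad K_r=\Big(1-r^2\sum_i\partial_i^2\Big)^{-1}.$$
Then
$$f:=g-K_rg=r^2\sum_{i,j}\partial_i\partial_jK_rS_{ij}-r^2\sum_i\partial_iK_r\mu_i .$$

By Plancherel's theorem, the first term on the right has $L^2$ norm at most $\|S\|_2$. The second is therefore an $L^2$ function, and its total mass is at most $Cr$. Since $|f|\le1$, we get $\|f\|_2^2\le\|f\|_2\|S\|_2+Cr$.

Also $\|\partial_iK_rg\|_2\le\|g\|_2/r$. Hence, for $h\in V_J$,
$$\|g(\cdot+h)-g\|_2\le2\|S\|_2+C\sqrt r+C|h|/r,$$
with $C$ independent of $k,r,h$. Letting $k\to\infty$, $\rho\to0$ and $r\to0$ in that order gives
$$\lim_{\rho\to0}\limsup_{k\to\infty}\sup_{h\in V_J,\ |h|\le\rho}\|g(\cdot+h)-g\|_2^2\le16d^2\,\bar\nu(J).\tag{6}$$

If $J$ is elementary, apply (6) to an interval $J'\subset J$ with $V_{J'}=V_J$ and $\bar\nu(J')$ arbitrarily small. On the set in (5), the corresponding $g$ satisfies $g(x)=1$ and $g(x+h)=0$. This proves (5) for elementary intervals.

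For general $J$, use the partition of Lemma 6(ii). Write $h=\sum h_l$ with $h_l\in V_{J_l}$ and $|h_l|\le C|h|$. By Lemma 6(iii), the set in (5) is covered by translates of the corresponding sets for the $J_l$, with $K$ slightly enlarged. So (5) holds for all $J$.

Now let $V_J=\mathbb R^d$, and put $f_+=\theta_{[b,b+1]}$ and $f_-=1-\theta_{[a-1,a]}$. Averaging (5) over $h$ gives
$$\lim_{\rho\to0}\limsup_{k\to\infty}\int_Kf_+(u_k(x))\,\frac1{|B_\rho|}\int_{B_\rho(x)}f_-(u_k(y))\,dy\,dx=0 .$$
For fixed $\rho$, the inner averages converge boundedly and pointwise as $k\to\infty$. It follows that $\langle\nu_x,f_+\rangle\langle\nu_x,f_-\rangle=0$ a.e. Thus, outside one null set,
$$\nu_x((-\infty,a))\,\nu_x((b,\infty))=0\quad\text{for all rational }a<b\text{ with }V_{[a,b]}=\mathbb R^d.$$

Suppose that the convex hull of $\operatorname{supp}\nu_x$ were an interval $J$ with $V_J=\mathbb R^d$. Lemma 6(i) would give such a rational interval in the interior of $J$, a contradiction. So $V_J\neq\mathbb R^d$, and any nonzero $\xi\perp V_J$ works. If the hull is a point there is nothing to prove. ∎

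### 3.2. Proof of Theorem 4

Let $x_0$ be a Lebesgue point of $x\mapsto\Phi(x,\cdot)\in C([-M,M];\mathbb R^d)$ for every $M$, and of $x\mapsto\langle\nu_x,f\rangle$ for every continuous $f$. By separability, almost every point qualifies.

Put $\nu=\nu_{x_0}$ and $\Phi_0=\Phi(x_0,\cdot)$, and fix $a<p<b$ as in the statement. Apply Lemma 5 to $\Phi_0$ on $J_-=[a,p]$ and $J_+=[p,b]$, omitting an interval on which $\Phi_0$ is constant.

**Blow-up.** For each $q$, precompactness and weak convergence give
$$\operatorname{div}\big[\Phi(x,u_k\vee q)-\langle\nu_x,\Phi(x,\cdot\vee q)\rangle\big]\to0\quad\text{in }W^{-1,1}_{loc}.$$
Substitute $x=x_0+\rho y$ with $y\in B_1$. Replacing $\Phi(x,\cdot)$ by $\Phi_0$ and $\nu_x$ by $\nu$ changes the bracket by $o(1)$ in $L^1(B_1)$ as $\rho\to0$, uniformly in $k$.

A diagonal choice therefore gives a bounded sequence $z_k$ on $B_1$ which generates the constant Young measure $\nu$, and for which $\operatorname{div}F_i(z_k)\to0$ in $W^{-1,1}(B_1)$ for all the finitely many $F_i$.

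**Fourier estimate.** Fix a real $\zeta\in C_c^\infty(B_1)$ with $\|\zeta\|_2=1$. For continuous $f$, let $[f]_k$ be the unitary Fourier transform of $\zeta\,(f(z_k)-\langle\nu,f\rangle)$. Then $[f]_k\to0$ boundedly and pointwise, and
$$\int[f]_k\overline{[g]_k}\to\operatorname{Cov}_\nu(f,g).$$

Consider
$$H_k=(1-\Delta)^{-1/2}\operatorname{div}\big[\zeta\,(F_i(z_k)-\langle\nu,F_i\rangle)\big].$$
The term containing $\nabla\zeta$ tends to $0$ in $L^2$ by Rellich's theorem. The other term tends to $0$ in measure, because $(1-\Delta)^{-1/2}$ and $\nabla(1-\Delta)^{-1/2}$ are of weak type $(1,1)$. By Mikhlin's theorem $H_k$ is bounded in $L^{3/2}\cap L^3$. Hence $H_k\to0$ in $L^2$.

Since $[F_i]_k\to0$ in $L^2_{loc}$, it follows that $|\xi|^{-1}\xi\cdot[F_i]_k\to0$ in $L^2$. With $\ell_i(\xi)=e_i\cdot\xi/|\xi|$ and $J=J_\pm$, this reads
$$\ell_i[\theta_J]_k+\sum_j\ell_j[R_{ij}]_k\to0\quad\text{in }L^2 .$$
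So on any set $\Sigma$ where $|\ell|$ is bounded below,
$$\limsup_k\|[\theta_J]_k\|_{L^2(\Sigma)}\le\langle\nu,|R|^2\rangle^{1/2}\le2d\,\nu(\operatorname{int}J)^{1/2}.$$

**Conclusion.** Since $V_{J_-}+V_{J_+}=\mathbb R^d$, we can partition $\mathbb R^d\setminus\{0\}$ into one such set for $J_-$ and one for $J_+$. Both $\theta_{J_\pm}$ have variance at most $1/4$. The Cauchy–Schwarz inequality on each of the two sets gives
$$\operatorname{Cov}_\nu(\theta_{J_-},\theta_{J_+})\le d\big(\nu((a,p))^{1/2}+\nu((p,b))^{1/2}\big).$$
As $\theta_{J_-}\theta_{J_+}=\theta_{J_+}$, the covariance equals $\langle\nu,1-\theta_{J_-}\rangle\langle\nu,\theta_{J_+}\rangle$. This is at least the left side of (3). ∎

### 3.3. Precompactness does not suffice in Theorem 3

Let $d=3$ and $\Phi=(\theta_{[0,1]},\theta_{[1,2]},\theta_{[2,3]})$. Let $\chi$ be the $1$-periodic indicator of $[0,\frac12)$. Define
$$u_k=\begin{cases}2\chi(k^2x_3)&\text{where }\chi(kx_2)=1,\\ 1+2\chi(k^2x_1)&\text{elsewhere.}\end{cases}$$
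With $f_i=\mathbf 1_{\{u_k\ge i\}}$, each $\operatorname{div}\Phi(u_k\vee p)$ is a fixed linear combination of the $\partial_{x_i}f_i$. We have $\partial_{x_1}f_1=\partial_{x_3}f_3=0$.

The function $f_2-\frac12$ is a sum of two terms $\alpha(kx_2)\big(\chi(k^2x_l)-\frac12\big)$, with $\alpha$ bounded and periodic and $l\ne2$. For smooth $\alpha$, the $x_2$-derivative of such a term is the $x_l$-derivative of a function of size $O(1/k)$. Approximating $\alpha$ in $L^2$ shows that $\partial_{x_2}f_2\to0$ in $H^{-1}_{loc}$.

So the precompactness hypothesis of [9] holds. However, $\nu_x$ is uniform on $\{0,1,2,3\}$ and $V_{[0,3]}=\mathbb R^3$.

## 4. The long-time estimate

From now on $\Phi=(s,\varphi,A)$ and $N=\dim Z$.

### 4.1. The velocities

Put $Y_J=\mathbb R(1,c_J)+\{0\}\times W_J\subset\mathbb R^{1+n}$. Then
$$Y_J\text{ is spanned by the vectors }(e^0,e')\text{ and the spaces }\{0\}\times\operatorname{Ran}e'',\quad e\in V_J.\tag{7}$$
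Indeed, by monotonicity of $A$, the function $\xi\cdot A\xi$ is constant on $J$ if and only if $A\xi$ is. So both sides of (7) have the same orthogonal complement: the set of $(\xi_0,\xi)$ for which $\xi_0s+\xi\cdot\varphi(s)$ and $A(s)\xi$ are constant on $J$.

Thus $V_J$ determines $Y_J$, $W_J$ and $c_J$. Also $Y_J$ increases with $J$, and $Y_{[a,b]}=Y_{[a,p]}+Y_{[p,b]}$. In particular $c(\lambda)$ is well defined, and
$$c(\lambda)\in c_J+W_J\qquad(a\le\lambda<b).\tag{8}$$

For fixed $q$, the map $\lambda\mapsto V_{[\lambda,q]}$ is monotone. Hence $\lambda\mapsto c_{[\lambda,q]}$ is a step function with finitely many values. Moreover, $c(\lambda)=c_{[\lambda,q_k]}$ for all large $k$, where $q_k=2^{-k}(\lfloor2^k\lambda\rfloor+1)$. So $c$ is Borel and has at most countably many values.

### 4.2. A multiplier lemma

Fix $J$ and take $e_i$ from Lemma 5. Note that $e_i^0>0$ and $e_i''\ge0$. For $e\in Z$ write $D_e=e^0\partial_t+e'\cdot\nabla-e'':D^2$. For $0<\sigma\le1$, the operator $L_i=D_{e_i}+\sigma e_i^0$ has symbol
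$$\ell_i(\xi_0,\xi)=\sigma e_i^0+\xi\cdot e_i''\xi+\mathrm i\,(e_i^0\xi_0+e_i'\cdot\xi).$$

**Lemma 7.** The function $\sigma\ell_i/|\ell|^2$ is the Fourier multiplier of convolution with a real finite measure $\kappa_i^\sigma$ on $Y_J$. In total variation, $\|\kappa_i^\sigma\|\le C_J$. For each $h\in Y_J$, $\|\kappa_i^\sigma(\cdot+h)-\kappa_i^\sigma\|\to0$ as $\sigma\to0$.

*Proof.* Let $Y'=\operatorname{span}\{(e_i^0,e_i')\}$ and $Y''=\{0\}\times\operatorname{Ran}\sum_ie_i''$. By (7), $Y_J=Y'+Y''$. Choose a basis $(f_l)$ of $Y_J$ containing a basis $(f_l)_{l\in\Lambda'}$ of $Y'$ and a basis $(f_l)_{l\in\Lambda''}$ of $Y''$. Put $\zeta_l=f_l\cdot(\xi_0,\xi)$.

Each $\ell_i$ is the sum of $\sigma e_i^0$, a linear form in $(\zeta_l)_{\Lambda'}$ and a quadratic form in $(\zeta_l)_{\Lambda''}$. Considering real and imaginary parts gives
$$|\ell|\gtrsim\sigma+\sum_{\Lambda'}|\zeta_l|+\sum_{\Lambda''}\zeta_l^2 .$$
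All constants in this proof are independent of $\sigma$.

Substitute $\zeta_l=s_l\eta_l$, where $s_l=\sigma$ for $l\in\Lambda'$ and $s_l=\sqrt\sigma$ otherwise. Put $q=\ell/\sigma$ and $\langle\eta\rangle=(1+|\eta|^2)^{1/2}$. Since $s_l^2\le\sigma$,
$$|q|\gtrsim1+\sum_{\Lambda'}\langle\eta_l\rangle+\sum_{\Lambda''}\sigma^{-1}s_l^2\langle\eta_l\rangle^2\gtrsim\langle\eta\rangle .$$

Each $q_i$ is a fixed linear combination of the monomials $1$, $\eta_l$ with $l\in\Lambda'$, and $\sigma^{-1}s_ls_{l'}\eta_l\eta_{l'}$ with $l,l'\in\Lambda''$. Hence $|\partial^\alpha q_i|\lesssim|q|\prod_l\langle\eta_l\rangle^{-\alpha_l}$. By the Leibniz rule, $M_i=q_i/|q|^2$ satisfies
$$|\partial^\alpha M_i|\le C_\alpha\langle\eta\rangle^{-1}\prod_l\langle\eta_l\rangle^{-\alpha_l}.$$

Split $M_i$ by a product of one-dimensional dyadic partitions of unity. Consider the piece where $\langle\eta_l\rangle\sim2^{j_l}$, $j_l\ge0$. After rescaling each variable, it is supported in a fixed cube and all its derivatives are $O(2^{-\max j_l})$. So its inverse Fourier transform has $L^1$ norm $O(2^{-\max j_l})$, and the gradient of that transform has $L^1$ norm $O(1)$.

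The first bounds are summable over $(j_l)$. Therefore the kernels $\check M_i$ are bounded in $L^1$ and equicontinuous under translations in $L^1$, uniformly in $\sigma$. They are real because $M_i(-\eta)=\overline{M_i(\eta)}$.

Let $\kappa_i^\sigma$ be the image of $\check M_i(y)\,dy$ under $y\mapsto\sum_l y_lf_l/s_l$. Translation by $h=\sum_l h_lf_l$ corresponds to translating $y$ by $(s_lh_l)_l$, which tends to $0$. ∎

### 4.3. The estimate

Let $\Pi_J$ be the orthogonal projection of $L^2(\Omega)$ onto the $W_J$-invariant functions, and let $Q_J=1-\Pi_J$. The operator $\Pi_J$ is a conditional expectation. It commutes with every $U_x$ and annihilates derivatives in directions of $W_J$.

**Proposition 8.** Let $u$ be a homogeneous solution. As $t\to\infty$, the law of $u(t)$ converges weakly to a measure $\nu$. For every interval $J$:

(a) $U_{tc_J}\Pi_J\theta_J(u(t))$ converges in $L^2(\Omega)$;

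(b) $\displaystyle\lim_{t\to\infty}\|Q_J\theta_J(u(t))\|_2\le2N\sqrt{\nu(J)}$.

*Proof.* We drop the subscript $J$ from $\theta,\Pi,Q$. The group $\mathbb R^{1+n}$ acts on $X=\mathbb R\times\Omega$ by $(t,\omega)\mapsto(t+s,\tau_y\omega)$. Derivatives and convolutions on $X$ refer to this action.

For continuous $F$, let $F^\varepsilon$ be the convolution of $F(u)$ with a standard nonnegative mollifier of radius $\varepsilon<1$, for $t\ge1$. At every Lebesgue time, $F^\varepsilon(t)\to F(u(t))$ in $L^1(\Omega)$.

**Step 1: dissipation.** By (1), $\gamma_k^\varepsilon:=-\mathcal D[\Phi(\cdot\vee k)]^\varepsilon\ge0$. Spatial derivatives have zero expectation, so
$$\|\gamma_k^\varepsilon(t)\|_1=-\frac d{dt}\,\mathbb E(\cdot\vee k)^\varepsilon(t).$$
Thus $\mathbb E[u(t)\vee k]$ is nonincreasing and has a limit. Moreover, for $T\ge2$,
$$\int_T^\infty\|\gamma_k^\varepsilon(t)\|_1\,dt\le\delta_k(T),\qquad\lim_{T\to\infty}\delta_k(T)=0,\tag{9}$$
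with $\delta_k$ independent of $\varepsilon$. The functions $s\vee k$ and the constants span a dense subspace of the continuous functions on any bounded interval. So the laws of $u(t)$ converge.

**Step 2: proof of (a).** Let $F(s)=\Phi(s\vee a)-\Phi(s\vee b)+\Phi(b)-\Phi(a)\in V_J$. Then $F^0=(b-a)\theta$. By (7), $F'-F^0c_J\in W_J$ and $\operatorname{Ran}F''\subset W_J$. Applying $\Pi$ to $\mathcal DF^\varepsilon=\gamma_b^\varepsilon-\gamma_a^\varepsilon$ gives
$$(b-a)\frac d{dt}\,U_{tc_J}\Pi\theta^\varepsilon=U_{tc_J}\Pi(\gamma_b^\varepsilon-\gamma_a^\varepsilon).$$
Integrate in time, use (9) and let $\varepsilon\to0$. This shows that $U_{tc_J}\Pi\theta(u(t))$ is Cauchy in $L^1$. It is uniformly bounded, so (a) follows.

The limit in (b) now exists, because $\|Q\theta(u(t))\|_2^2=\|\theta(u(t))\|_2^2-\|\Pi\theta(u(t))\|_2^2$.

**Step 3: an energy inequality.** Let $g,S_{ij},\mu_i$ be real functions on $X$, smooth along the action, with all derivatives in $L^1\cap L^\infty$. Suppose that
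$$|g|\le1,\qquad L_ig+\sum_jL_jS_{ij}=\mu_i .$$
Put $\psi_i=\sigma^{-1}\kappa_i^\sigma*g$. The symbol identities in Lemma 7 give $\sum_iL_i^*\psi_i=g$ and $L_j\psi_i=L_i\psi_j$. All these operators commute, so integration by parts yields
$$\sum_{i,j}\|L_j^*\psi_i\|_2^2=\sum_{i,j}\langle L_j\psi_i,L_i\psi_j\rangle=\sum_{i,j}\langle L_i^*\psi_i,L_j^*\psi_j\rangle=\|g\|_2^2 .$$
Therefore
$$\|g\|_2^2=\sum_i\langle L_ig,\psi_i\rangle\le\|S\|_2\|g\|_2+\sum_i\langle\mu_i,\psi_i\rangle.$$
Writing $\tilde\kappa$ for the reflection of $\kappa$, we obtain
$$\sigma\|g\|_{L^2(X)}^2\le\sigma\|S\|_{L^2(X)}^2+2\sum_i\|\tilde\kappa_i^\sigma*\mu_i\|_{L^1(X)}.\tag{10}$$

**Step 4: proof of (b).** By (4),
$$D_{e_i}\theta^\varepsilon+\sum_jD_{e_j}R_{ij}^\varepsilon=\gamma_{p_i}^\varepsilon-\gamma_a^\varepsilon .$$
Let $\chi$ be smooth and nondecreasing, with $\chi=0$ for $t\le T$ and $\chi=1$ for $t\ge T+1$. Put $\rho(t)=\chi(t)e^{-\sigma t}$. Step 3 applies to
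$$g=\rho\,Q\theta^\varepsilon,\qquad S=\rho\,QR^\varepsilon,\qquad\mu_i=\rho\,Q(\gamma_{p_i}^\varepsilon-\gamma_a^\varepsilon)+\dot\chi\,e^{-\sigma t}Q(F_i^0)^\varepsilon .$$
Use (9) and (10), and let $\varepsilon\to0$. With $b_i=\dot\chi\,QF_i^0(u)$, we get
$$\begin{aligned}\sigma\int\rho^2\|Q\theta(u(t))\|_2^2\,dt\le{}&\sigma\int\rho^2\|R(u(t))\|_2^2\,dt+4C_J\sum_i\big(\delta_a(T)+\delta_{p_i}(T)\big)\\&+2\sum_i\|\tilde\kappa_i^\sigma*(e^{-\sigma t}b_i)\|_{L^1(X)}.\end{aligned}\tag{11}$$

The last sum tends to $0$ as $\sigma\to0$. To see this, note that $e^{-\sigma t}b_i\to b_i$ in $L^1(X)$. In $L^2([T,T+1]\times\Omega)$, the function $b_i$ is orthogonal to all $W_J$-invariant functions. It is therefore a limit, in $L^2$ and hence in $L^1$, of finite sums of functions $U_yf-f$ with $y\in W_J$. Lemma 7 gives $\|\tilde\kappa_i^\sigma*(U_yf-f)\|_1\to0$ for each of these. The uniform bound on $\|\kappa_i^\sigma\|$ completes the argument.

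As $\sigma\to0$, we have $\sigma\int\rho^2h\,dt\to\frac12h(\infty)$ for every bounded function $h$ with a limit at infinity. Let $\sigma\to0$ and then $T\to\infty$ in (11). The result is
$$\lim_{t\to\infty}\|Q\theta(u(t))\|_2^2\le\langle\nu,|R|^2\rangle\le4N^2\nu(J).\qquad∎$$

## 5. Proof of Theorem 1

Inclusions between events are understood up to null sets. We use two elementary facts.

**Separation.** Let $E,F$ be events and $W\subset\mathbb R^n$ a subspace. Suppose that $\langle U_y\mathbf 1_E,\mathbf 1_F\rangle=0$ for all $y\in W$, or that $W=\mathbb Rh$ and $\langle U_{th}\mathbf 1_E,\mathbf 1_F\rangle\to0$ as $t\to\infty$. Then there is a $W$-invariant event $H$ with $E\subset H\subset F^c$.

Indeed, let $\Pi$ project onto the $W$-invariant functions. The mean ergodic theorem gives $\langle\Pi\mathbf 1_E,\mathbf 1_F\rangle=0$. Take $H=\{\Pi\mathbf 1_E>0\}$.

**Stacking.** Let $\nu$ be a compactly supported probability measure. Let $E_\lambda$, for $\lambda$ outside a countable set, be decreasing events with $\mathbb P(E_\lambda)=\nu((\lambda,\infty))$. Then $w=\int(\mathbf 1_{E_\lambda}-\mathbf 1_{\{\lambda<0\}})\,d\lambda$ has law $\nu$, and $\{w>\lambda\}=E_\lambda$ for all those $\lambda$.

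Indeed, $\{w>\lambda\}\subset E_\lambda\subset\{w\ge\lambda\}$. This identifies the law, and the first inclusion is then an equality because both events have the same probability.

Note also that
$$G_tv=\int_{\mathbb R}\big(U_{-tc(\lambda)}\mathbf 1_{\{v>\lambda\}}-\mathbf 1_{\{\lambda<0\}}\big)\,d\lambda.\tag{12}$$

### 5.1. Existence of the profile

**Level sets converge in moving frames.** Let $\nu$ be as in Proposition 8, and let $\lambda$ not be an atom of $\nu$. If $a\le\lambda<b$, then $|\mathbf 1_{(\lambda,\infty)}-\theta_J|\le\mathbf 1_J$. So Proposition 8(b) gives
$$\limsup_{t\to\infty}\|\mathbf 1_{\{u(t)>\lambda\}}-\Pi_J\theta_J(u(t))\|_2\le(2N+1)\sqrt{\nu(J)}.\tag{13}$$

Take $J=[\lambda,\lambda+\delta]$ with $\delta$ small. Then $c_J=c(\lambda)$, and $\nu(J)$ is arbitrarily small. By (13) and Proposition 8(a), $U_{tc(\lambda)}\mathbf 1_{\{u(t)>\lambda\}}$ is Cauchy in $L^2$. Its limit is an indicator $\mathbf 1_{E_\lambda}$ with $\mathbb P(E_\lambda)=\nu((\lambda,\infty))$. By (13),
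$$\|Q_J\mathbf 1_{E_\lambda}\|_2\le(2N+1)\sqrt{\nu(J)}\qquad\text{whenever }a\le\lambda<b.\tag{14}$$

Define $E_\lambda(t)$ by $\mathbf 1_{E_\lambda(t)}=U_{-tc(\lambda)}\mathbf 1_{E_\lambda}$.

**The moving sets are nested at all times.** Let $\lambda<\mu$ be non-atoms, and put $h=c(\lambda)-c(\mu)$. Since $\{u(t)>\mu\}\subset\{u(t)>\lambda\}$,
$$\mathbb P\big(E_\mu(t)\setminus E_\lambda(t)\big)=\langle U_{th}\mathbf 1_{E_\mu},1-\mathbf 1_{E_\lambda}\rangle\to0\qquad(t\to\infty).$$
By separation, this quantity vanishes for every $t\in\mathbb R$.

By stacking, there are functions $w(t)$ with $\{w(t)>\lambda\}=E_\lambda(t)$ for all non-atoms $\lambda$. Put $v=w(0)$. By (12), $w(t)=G_tv$. Dominated convergence gives
$$\|u(t)-w(t)\|_1=\int\|\mathbf 1_{\{u(t)>\lambda\}}-\mathbf 1_{E_\lambda(t)}\|_1\,d\lambda\to0 .$$

**The profile belongs to $\mathcal P$.** We claim that for every $J=[a,b]$,
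$$\mathbb P\big(w(t)\ge b,\ U_yw(t+s)\le a\big)=0\qquad(t\in\mathbb R,\ (s,y)\in Y_J).\tag{15}$$

Suppose first that $J$ is elementary. Take $J'\subset J$ with $V_{J'}=V_J$, and a non-atom $\lambda$ in the interior of $J'$. By (8), $y'=y-sc(\lambda)\in W_{J'}$. By (14), the probability in (15) is at most
$$\|\mathbf 1_{E_\lambda(t)}-U_y\mathbf 1_{E_\lambda(t+s)}\|_2^2=\|\mathbf 1_{E_\lambda}-U_{y'}\mathbf 1_{E_\lambda}\|_2^2\le4(2N+1)^2\nu(J').$$
This can be made arbitrarily small.

For general $J$, take a partition into elementary intervals $J_l$ and write $(s,y)=\sum_lh_l$ with $h_l\in Y_{J_l}$. Apply Lemma 6(iii) to $(t,x)\mapsto w(t,\tau_x\omega)$. It covers the event in (15) by finitely many translates of null events. This proves (15).

Taking $t=s=0$ in (15) gives (2).

### 5.2. Part (ii) and uniqueness

Let $v\in\mathcal P$ and $w(t)=G_tv$. For every $\lambda$, define $\mathbf 1_{E_\lambda(t)}=U_{-tc(\lambda)}\mathbf 1_{\{v>\lambda\}}$.

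Let $\lambda<\mu$ and $\delta>0$. By (8), $y=t(c(\lambda)-c(\mu))$ belongs to $W_{[\lambda,\mu+\delta]}$. So (2) gives $U_y\mathbf 1_{\{v\ge\mu+\delta\}}\le\mathbf 1_{\{v>\lambda\}}$. Letting $\delta\to0$, we find $E_\mu(t)\subset E_\lambda(t)$. By stacking,
$$\{w(t)>\lambda\}=E_\lambda(t)\qquad\text{for all }\lambda\text{ and }t.$$

Hence, for $v,\tilde v\in\mathcal P$,
$$\|(G_tv-G_t\tilde v)^+\|_1=\int\mathbb P(v>\lambda\ge\tilde v)\,d\lambda=\|(v-\tilde v)^+\|_1 .$$
This also proves uniqueness in (i).

It remains to show that $w$ solves the equation. For $J=[a,b]$, condition (2) and separation give a $W_J$-invariant event $H_J$ with $\{v\ge b\}\subset H_J\subset\{v>a\}$. Put $\mathbf 1_{H_J(t)}=U_{-tc_J}\mathbf 1_{H_J}$. As a function on $X$, this is invariant under $Y_J$. By (7), it is annihilated by $D_e$ for every $e\in V_J$.

By (8), we may replace $c_J$ in the definition of $H_J(t)$ by any $c(\lambda)$ with $a\le\lambda<b$. Taking $\lambda=a$ gives $H_J(t)\subset E_a(t)$. Also
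$$\mathbb P\big(E_\lambda(t)\setminus H_J(t)\big)\le\mathbb P(\lambda<v<b)\to0\qquad(\lambda\uparrow b).$$
Therefore
$$\{w(t)\ge b\}\subset H_J(t)\subset\{w(t)>a\}.\tag{16}$$

Partition an interval containing the range of $v$ into intervals $J_l=[a_{l-1},a_l]$ of length at most $\varepsilon$. By (16), the events $H_{J_l}(t)$ decrease with $l$, and
$$w_\varepsilon=a_0+\sum_l(a_l-a_{l-1})\mathbf 1_{H_{J_l}(t)}$$
satisfies $|w_\varepsilon-w|\le\varepsilon$. For every $k$,
$$\Phi(w_\varepsilon\vee k)=\Phi(a_0\vee k)+\sum_l\big[\Phi(a_l\vee k)-\Phi(a_{l-1}\vee k)\big]\mathbf 1_{H_{J_l}(t)} .$$
The $l$-th bracket belongs to $V_{J_l}$, so $\mathcal D\Phi(w_\varepsilon\vee k)=0$. Letting $\varepsilon\to0$ gives $\mathcal D\Phi(w\vee k)=0$. For $k$ below the range of $w$, this is the equation itself. ∎

## 6. Consequences and an example

### Almost periodic solutions

Let $\Gamma\subset\mathbb R^n$ be a countable group. Let $\Omega$ be its compact dual with Haar measure, and let $\tau_x$ be multiplication by the character $\xi\mapsto e^{2\pi\mathrm i\xi\cdot x}$. The Besicovitch space $\mathcal B^1_\Gamma$ of functions with spectrum in $\Gamma$ is isometric to $L^1(\Omega)$. The isometry preserves order, translations, and continuous functions of bounded elements.

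Let $u\in C([0,\infty);\mathcal B^1_\Gamma)$ be bounded and satisfy (1). For $A=0$, every entropy solution with data in $\mathcal B^1_\Gamma\cap L^\infty$ has this continuity property [11].

Test (1) against the translates by $y$ of a nonnegative test function. The result is a function of $y$ with a fixed sign. It is a finite sum of integrals $\iint F(u(t,x+y))\phi(t,x)\,dx\,dt$, with $F$ continuous and $\phi\in C_c^\infty$.

By Fatou's lemma, the Besicovitch seminorm satisfies Minkowski's integral inequality for uniformly bounded families over a bounded parameter set. So these integrals agree with the corresponding Bochner integrals in $\mathcal B^1_\Gamma$, and the sign passes to $L^1(\Omega)$. Countably many levels and test functions suffice, so the image of $u$ is a homogeneous solution. Thus Theorem 1 holds for $u$ in the Besicovitch norm.

### Proof of Corollary 2

Note first that every $W_J$-invariant function with values in $J$ belongs to $\mathcal P$. Indeed, the event in (2) is null unless $[a,b]\subset J$, and in that case $W_{[a,b]}\subset W_J$.

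(a) Suppose $v_-<v_+$. By Lemma 6(i), there is $J\subset(v_-,v_+)$ with $W_J=W_{[v_-,v_+]}$. The $W_J$-invariant event $H_J$ of §5.2 has probability strictly between $0$ and $1$. So this subspace does not act ergodically. Since $I=\mathbb Ev\in(v_-,v_+)$, the stated condition is sufficient for decay.

Conversely, let $I$ be interior to $J$ and let $H$ be a nontrivial $W_J$-invariant event. For small $\delta>0$, the function $v=I+\delta(\mathbf 1_H-\mathbb P(H))$ belongs to $\mathcal P$. The solution $G_tv$ has the law of $v$ at all times, so it does not decay.

(b) By Fourier expansion, $W_J$ acts ergodically if and only if $\Gamma\cap W_J^\perp=\{0\}$. Since $\mathbb E[(v_+-v)(v-v_-)]\ge0$,
$$\lim_{t\to\infty}\|u(t)-I\|_2^2=\|v-I\|_2^2\le(v_+-I)(I-v_-).$$
Together with (a), this gives the upper bound.

For the lower bound, let $0\ne\xi\in\Gamma\cap W_{[a,b]}^\perp$. Take $v=h(\xi\cdot x)$, where $h$ is $1$-periodic, has mean $I$, and takes only the values $a$ and $b$. Then $v\in\mathcal P$ and $\|G_tv-I\|_2^2=(b-I)(I-a)$.

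(c) If $v$ is not constant, (a) forces $W_{[v_-,v_+]}=\{0\}$. By (8), $c(\lambda)$ is then constant on $[v_-,v_+)$, and (12) gives the claim. ∎

### Infinitely many waves are needed

Let $n=2$, $L=\mathbb Z^2$, $A=0$ and $\varphi=(f,0)$. Choose $f\in C^\infty$ with pairwise distinct constant slopes $s_j$ on disjoint intervals $J_j\subset(0,1)$, $j\ge1$. For example, let the derivative of $f$ be a sum of disjoint plateau functions with rapidly decreasing heights.

Let $\zeta_j(x_2)\ge0$ be nonzero, smooth, periodic, and supported where $\sin2\pi x_2\in\operatorname{int}J_j$. For sufficiently small $\varepsilon_j>0$, the function
$$u=\sin2\pi x_2+\sum_j\varepsilon_j\zeta_j(x_2)\sin2\pi(x_1-s_jt)$$
is smooth and takes values in $J_j$ on the support of $\zeta_j$. It is therefore a classical solution.

Its Fourier coefficient at $(1,0)$ is an almost periodic function of $t$ with infinitely many frequencies. For a finite sum of $L$-periodic travelling waves, that coefficient is a trigonometric polynomial. A nonzero almost periodic function cannot tend to zero, so $u$ is not asymptotic to any such finite sum.
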